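\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Levi-flat hypersurfaces in complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a minimal lamination of a complex torus by complex
hypersurfaces is linear, is a smooth divisor, or is pulled back from a
torus of dimension two. No transverse regularity is assumed. It follows
that a closed connected Levi-flat hypersurface of class $C^0$ in a torus
of dimension $n\ge 3$ is invariant under a complex linear subspace of
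dimension $n-2$. If the torus is simple, the hypersurface is a translate
of a real subtorus.
\end{abstract}

\maketitle

\section{\bf Introduction}

Constructions of Nemirovski \cite{Ne} and Ohsawa \cite{Oh1} show that a
closed Levi-flat hypersurface in a complex torus can have curved leaves.
Let $F$ be a complex torus, and let $\ell\ne0$ be a complex linear form
whose real part is integral on the lattice of $F$. On an elliptic curve
$C$ take a meromorphic $1$-form $\theta$ with two simple poles, with
residues $\pm1/2\pi i$, and with periods of integral real part. The
closure of
$$\Big\{(z,w)\in F\times C:\ \re\Big(\ell(z)+\int^w\theta\Big)\in\tfrac12\Z\Big\}$$
is a Levi-flat hypersurface, called a {\it Levi scroll}. This example
needs a map onto an elliptic curve, and it leads to

\vskip 2mm

\noindent {\bf Problem 1}: {\it What are the closed Levi-flat
hypersurfaces of a complex torus? In a simple torus of dimension
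$n\ge3$, is each of them a translate of a real subtorus?}

\vskip 2mm

This is the flat counterpart of the Levi-flat problem in projective
space, surveyed in \cite{Sk}. For $n\ge3$, closed Levi-flat hypersurfaces
in $\C P^n$ were excluded by Lins Neto \cite{LN} in the real analytic
case, by Siu \cite{Si} in the smooth case, and by Cao and Shaw \cite{CS}
in the Lipschitz case. Both problems belong to the study of exceptional
minimal sets. For tori the general question is

\vskip 2mm

\noindent {\bf Problem 2}: {\it Which minimal laminations by complex
hypersurfaces does a complex torus contain?}

\vskip 2mm

The closest earlier results assume analyticity, or smoothness together
with a curvature condition. Ghys \cite{Gh} classified the nonsingular
holomorphic foliations of codimension one on tori. Brunella
\cite{Br1}, \cite{Br2} described the singular ones and studied their
invariant sets. Ohsawa classified the real analytic Levi-flat
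hypersurfaces of two-dimensional tori which contain a complex line
\cite{Oh1}. He also proved that a real analytic Levi-flat hypersurface
in a compact K\"ahler manifold of dimension at least three cannot have
Stein complement \cite{Oh2}. In the same range of dimensions, smooth
Levi-flat hypersurfaces with positive normal bundle are excluded in
\cite{Bk} and \cite{BI}. To our knowledge, the second question in
Problem 1 was open even for hypersurfaces of class $C^\infty$.

Our starting point is an idea of Fang and Mendon\c ca \cite{FM}. They
remove a tube around a totally geodesic submanifold of small codimension
in a positively curved manifold. By the second variation formula, every
arc in the exterior with ends on the tube can then be pushed into the
boundary of the tube. We apply this idea to the space of chords between
two leaves, where the tube consists of the short chords. The same circle
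of ideas contains Frankel's theorem \cite{Fr}, the connectedness
principle of \cite{FMR}, and its CR version \cite{NW}. For algebraic
subvarieties the corresponding connectedness theorems are due to Fulton
and Hansen \cite{FH} and, in abelian varieties, to Debarre \cite{De}.

Three things have to be added here. A torus has no curvature, so the sign
of the second variation is obtained from the higher jets of the leaves.
Such jets are familiar from the theorem of Bloch and Ochiai \cite{Oc}.
The leaves are not compact, so we add a small proper weight, as in the
Omori--Yau maximum principle. Finally, the variational argument only
shows that the leaves are properly embedded in the universal cover. To
show that they are periodic we use the commutativity of the lattice.

\vskip 2mm

A {\it lamination} of a complex $n$-manifold is a nonempty closed set
$\La$ covered by compatible flow boxes. A flow box is a homeomorphism
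from $\mathbb D^{n-1}\times K$ onto an open subset of $\La$ which is a
holomorphic embedding on each plaque $\mathbb D^{n-1}\times\{k\}$. Here
$K$ is a locally compact metric space, and compatibility means that two
plaques meet in an open subset of each. Thus the leaves are always
complex hypersurfaces. A lamination is {\it minimal} if every leaf is
dense in it. It is a {\it Levi-flat hypersurface} if the spaces $K$ are
open intervals. This includes all closed real hypersurfaces of class
$C^2$ with vanishing Levi form. A lamination of a torus is {\it linear}
if its leaves are images of parallel affine hyperplanes.

We can now state the results.

\begin{theorem}
Let $\La$ be a minimal lamination of a complex torus $T$ of dimension
$n\ge3$. Then one of the following holds:

(1.1.1) $\La$ is linear;

(1.1.2) $\La$ consists of one compact leaf, that is, it is a smooth
divisor;

(1.1.3) $\La$ is the preimage of a minimal lamination under a
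holomorphic homomorphism, with connected fibers, from $T$ onto a torus of
dimension two.
\end{theorem}

The next theorem needs no minimality.

\begin{theorem}
Let $M$ be a closed connected Levi-flat hypersurface in a complex torus
$T$ of dimension $n\ge3$. Then all leaves of $M$ are invariant under one
complex linear subspace of dimension $n-2$. Moreover, one of the
following holds:

(1.2.1) $M$ is a translate of a real subtorus;

(1.2.2) $M$ is the preimage of a Levi-flat hypersurface in a quotient
torus of dimension two;

(1.2.3) there is a holomorphic map from $T$ onto an elliptic curve such
that the closure of every leaf contains a fiber, and this fiber is a leaf.
\end{theorem}

The Levi scrolls belong to (1.2.3). The two theorems immediately give the
following answer to the second question in Problem 1.

\begin{corollary}
Let $T$ be a complex torus of dimension $n\ge3$ with no quotient torus of
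dimension one or two, for example a simple torus. Then every closed
connected Levi-flat hypersurface in $T$ is a translate of a real
subtorus, and every minimal lamination of $T$ is linear or is a smooth
divisor.
\end{corollary}

\noindent {\bf Remark 1.4}: For a torus with a two-dimensional quotient,
the theorems reduce cases (1.1.3) and (1.2.2) to that quotient. We do not
solve Problems 1 and 2 in dimension two.

\section{\bf Two key lemmas}

Let $W=\C^m$, $m\ge2$, with a Hermitian product which is linear in the
first variable. Let $\G\subset W$ be a subgroup, not necessarily
discrete, such that some compact set meets every $\G$-orbit. A lamination
$\La$ of $W$ is {\it $\G$-periodic} if the translations in $\G$ preserve
$\La$ and take plaques to plaques. We write $L_x$ for the leaf through
$x$, $d$ for the distance along leaves, and $\alpha$ for the second
fundamental form. The form $\alpha$ is complex bilinear.

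By Cauchy's formula, all derivatives of a flow box along the plaques are
continuous. The translates of finitely many flow boxes cover $\La$. Hence
the leaves are complete, $\alpha$ is bounded, and there is $r>0$ with the
following properties.

(2.0.1) If $d(x,y)\le r$, then $|x-y|\ge d(x,y)/2$.

(2.0.2) If $x_j\to x$ in $\La$ and $y\in L_x$, there are
$y_j\in L_{x_j}$ with $y_j\to y$.

(2.0.3) If $x_j\to x$, $y_j\to y$ and $d(x_j,y_j)\le r$, then $x$ and $y$
lie in one plaque.

For a leaf $L$ put $E(L)=\bigcap_{x\in L}T_xL$. This is the largest
complex linear subspace whose translations preserve $L$. By the identity
principle, it can be computed on any nonempty open subset of $L$. By
(2.0.2), the leaves invariant under a given subspace form a closed set.

The first lemma is the second variation estimate. The {\it index} of a
real quadratic form is the largest dimension of a subspace on which it is
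negative definite. We write $g$ for the Riemannian metric.

\begin{lemma}
Let $\La,\La'$ be periodic laminations of $W$, and assume that $E(L)=0$
for every leaf $L$ of $\La$. There is a bounded function $u\ge0$ on
$\La$, smooth along the leaves, with the following property. Given
$0<\eta<R$ and a sufficiently small $\e>0$, there is $\kappa>0$ such
that, for all leaves $L\subset\La$ and $L'\subset\La'$, the function
$$\Phi(x,y)=|x-y|^2-\e\,u(x)\qquad\text{on }L\times L'$$
satisfies $\operatorname{index}(\n^2\Phi+\kappa g)\ge m-1$ at every point
where
$$\eta\le|x-y|\le R\quad\text{and}\quad|d\Phi|\le\kappa.$$
\end{lemma}

\begin{proof}
We first construct $u$. For $x\in\La$, write $L_x-x$ near $0$ as the
graph of a holomorphic map $F_x:T_xL_x\to(T_xL_x)^\perp$. If $v$ is a
unit tangent vector, then $\p_vF_x\not\equiv0$, because $E(L_x)=0$. The
unit tangent vectors form a compact set modulo $\G$. Hence there is one
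integer $k\ge2$ such that the Taylor polynomial of degree $k$ of
$\p_vF_x$ is nonzero for all $(x,v)$.

Let $J^k$ be the complex manifold of $k$-jets at $0$ of smooth complex
hypersurfaces through $0$. It fibers holomorphically over the space of
hyperplanes $H\subset W$. The fiber over $H$ is the vector space of
polynomial maps $H\to H^\perp$ with terms of degrees $2,\dots,k$. The
squared Hermitian norm of such a polynomial defines a smooth function $U$
on $J^k$. Let $j(x)$ be the $k$-jet of $L_x-x$, and put $u=U\circ j$.
The map $j$ is holomorphic on each leaf. The function $u$ and its
leafwise derivatives are continuous and periodic, hence bounded.

Write $\mathcal Lu(v)=\n^2u(v,v)+\n^2u(iv,iv)$. The leaves are K\"ahler,
so this is four times the Levi form of $u$. Suppose that $v\ne0$ and
$\alpha(v,\cdot)=0$. Then $dj(v)$ is tangent to the fiber of $J^k$, and
it is the Taylor polynomial of $\p_vF_x$. On that fiber $U$ is a positive
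definite Hermitian form. Therefore $\mathcal Lu(v)=4U(dj(v))>0$. By
compactness there are $A,c>0$ such that
\begin{equation}\tag{2.1.1}
\mathcal Lu(v)+A|\alpha(v,\cdot)|^2\ge c|v|^2
\end{equation}
for all tangent vectors $v$, where
$|\alpha(v,\cdot)|=\max_{|w|=1}|\alpha(v,w)|$.

Now let $\phi=|x-y|^2$ and $\delta=x-y$. Assume that
$\eta\le|\delta|\le R$ and $|d\Phi|\le\e$. Below, $C$ denotes constants
which do not depend on $\e$, the leaves or the point. Since
$|d\phi|\le C\e$, the components of $\delta$ tangent to $L$ and to $L'$
have length at most $C\e$. Thus both tangent hyperplanes are $C\e$-close
to $\delta^\perp$. If $\Pi:T_xL\to T_yL'$ is the orthogonal projection,
we get
\begin{equation}\tag{2.1.2}
|v-\Pi v|\le C\e|v|.
\end{equation}
Define $S:T_xL\to T_xL$ by
$\langle\alpha(v,w),\delta\rangle=\langle w,Sv\rangle$. Then
$S(iv)=-iSv$. The normal space of $L$ is a complex line, and for small
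$\e$ the normal component of $\delta$ has length at least $\eta/2$. Hence
\begin{equation}\tag{2.1.3}
\tfrac\eta2|\alpha(v,\cdot)|\le|Sv|\le C|v|.
\end{equation}

For $a\in T_xL$ and $b\in T_yL'$, the second variation of the squared
length of the chord is
$$\n^2\phi\big((a,b),(a,b)\big)
=2|a-b|^2+2\re\langle\alpha_L(a,a)-\alpha_{L'}(b,b),\delta\rangle.$$
Put $t=A\e/\eta^2$, and consider the real linear map
$$\xi(v)=(v-tSv,\ \Pi v),\qquad\text{for which}\qquad
\xi(iv)=i\,(v+tSv,\ \Pi v).$$
Add the second variations in the directions $\xi(v)$ and $\xi(iv)$. The
terms containing $\alpha_{L'}$ cancel. Those containing $\alpha_L$ add up
to $-8t\re\langle\alpha_L(v,Sv),\delta\rangle=-8t|Sv|^2$. The total is
$$4|v-\Pi v|^2+(4t^2-8t)|Sv|^2.$$
Let $q(v)=\n^2\Phi(\xi(v),\xi(v))$. For small $\e$ we have $t\le1$, and
(2.1.1)--(2.1.3) give
\begin{align*}
q(v)+q(iv)&\le4|v-\Pi v|^2-4t|Sv|^2-\e\,\mathcal Lu(v)+C\e t|v|^2\\
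&\le-\e\big(\mathcal Lu(v)+A|\alpha(v,\cdot)|^2\big)+C\e^2|v|^2
\ \le\ -\tfrac12c\e|v|^2 .
\end{align*}
Also $|\xi(v)|^2\le5|v|^2$ for small $\e$. Choose
$0<\kappa<\min(\e,c\e/20)$, and put
$q_\kappa(v)=q(v)+\kappa|\xi(v)|^2$. Then $q_\kappa(v)+q_\kappa(iv)<0$
for $v\ne0$. A real subspace of $T_xL\cong\C^{m-1}$ on which
$q_\kappa\ge0$ therefore contains no complex line, so its dimension is at
most $m-1$. Thus $q_\kappa$ has index at least $m-1$. It is the pullback
of $\n^2\Phi+\kappa g$ by $\xi$, and the lemma follows.
\end{proof}

The second lemma is a noncompact version of \cite[Lemma 2.2]{FM}. The
set $\{\Phi\le a\}$ plays the role of the tube.

\begin{lemma}
Let $Y$ be a complete Riemannian manifold of bounded sectional curvature,
$\Phi$ a smooth function on $Y$, $a$ a regular value of $\Phi$, and
$b>a$. Suppose that, for some $\kappa>0$, the form $\n^2\Phi+\kappa g$
has index at least $\mu$ wherever $a\le\Phi\le b$ and $|d\Phi|\le\kappa$.

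(2.2.1) If $\mu\ge1$ and $\{\Phi<b\}$ is nonempty, then $\{\Phi\le a\}$
is nonempty.

(2.2.2) If $\mu\ge2$, then two points of $\{\Phi<a\}$ which are joined by
a path in $\{\Phi<b\}$ are joined by a path in $\{\Phi\le a\}$.
\end{lemma}

\begin{proof}
A complete manifold of bounded sectional curvature carries a smooth
proper function $\rho\ge0$ with $|d\rho|\le C$ and $|\n^2\rho|\le C$ for
some $C$; see \cite[Theorem 3.6]{Sh} or \cite{Ta}. On the manifold with
boundary $X=\{\Phi\ge a\}$ put
$$h=\sqrt{\Phi-a},\qquad\Psi=h+t\rho .$$
Let $P\subset\{\Phi<b\}$ be a point in the first case, and the given path
in the second. Choose $t>0$ so small that $2tC\sqrt{b-a}\le\kappa$ and
$\Psi<\sqrt{b-a}$ on $P\cap X$. Then choose a regular value
$\beta<\sqrt{b-a}$ of $\Psi$ on the interior of $X$, with $\Psi<\beta$ on
$P\cap X$. The set $X_\beta=\{\Psi\le\beta\}$ is compact and lies in
$\{\Phi<b\}$.

At an interior critical point of $\Psi$ in $X_\beta$ we have
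$d\Phi=-2th\,d\rho$, so $|d\Phi|\le\kappa$. Moreover,
$$2h\n^2\Psi=\n^2\Phi-2\,dh\otimes dh+2th\n^2\rho\le\n^2\Phi+\kappa g .$$
Hence this point has index at least $\mu$. Since $a$ is a regular value,
at interior points near the compact set $X_\beta\cap\p X$ we have
$$d\Psi(\n\Phi)=\frac{|d\Phi|^2}{2h}+t\,d\rho(\n\Phi)>0 .$$
So the critical points in $X_\beta$ stay away from $\p X$. After a
$C^2$-small perturbation supported near them, they are nondegenerate,
finite in number, and still of index at least $\mu$.

Choose a vector field on $X_\beta$ along which $\Psi$ decreases away from
the critical points. We take it equal to $-\n\Psi$ near the critical
points and to $-\n\Phi$ near $\p X$. Every trajectory either converges to
a critical point or reaches $\p X$ transversely in finite time. The
trajectories of the first kind fill finitely many stable manifolds, each
of codimension at least $\mu$.

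If $\mu\ge1$, either $P$ already lies in $\{\Phi\le a\}$, or some point
near $P$ flows to $\p X$. This proves (2.2.1). If $\mu\ge2$, perturb the
path $P$ with fixed ends, inside the open set
$\{\Phi<a\}\cup\{\Psi<\beta\}$, so that it misses the stable manifolds.
Move each of its points in $X$ to the point where its trajectory meets
$\p X$, and leave the other points fixed. By transversality this map is
continuous. It gives the path required in (2.2.2).
\end{proof}

\section{\bf Proofs of Theorems 1.1 and 1.2}

The two lemmas combine into the following connectedness statement.

\begin{lemma}
Let $\La,\La'$ be as in Lemma 2.1, and let $L\subset\La$ and
$L'\subset\La'$ be leaves, possibly equal.

(3.1.1) We have $\inf\{|x-y|:x\in L,\ y\in L'\}=0$.

(3.1.2) If $m\ge3$ and $\eta>0$, any two points of $L\times L'$ with
$|x-y|<\eta$ are joined by a path in $L\times L'$ along which
$|x-y|<2\eta$.
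\end{lemma}

\begin{proof}
The manifold $Y=L\times L'$ is connected and complete. By the Gauss
equation its curvature is bounded. Fix $\eta>0$. Let $P$ be a point of
$Y$, or a path joining the two given points. Choose $R>2\eta$ so that
$|x-y|^2<b$ on $P$, where $b=R^2-\eta^2$. Take $\Phi$ from Lemma 2.1,
with $\e$ so small that $\e u<\eta^2$. Let $a\in(\eta^2,2\eta^2)$ be a
regular value of $\Phi$.

On $\{a\le\Phi\le b\}$ we have $\eta\le|x-y|\le R$, so Lemma 2.2 applies
with $\mu=m-1$. Both assertions follow, because $\eta$ is arbitrary and
$$\{|x-y|<\eta\}\subset\{\Phi<a\},\qquad
\{\Phi\le a\}\subset\{|x-y|<2\eta\}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Write $T=V/\G_T$ with $V=\C^n$, and lift $\La$ to $V$. The leaves
invariant under a given subspace form a closed $\G_T$-invariant set. By
minimality, $E(L)$ is therefore the same subspace $E$ for all leaves. Let
$W=E^\perp$ and $m=\dim W$. If $m=1$, then (1.1.1) holds.

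Assume that $m\ge2$, and let $\G$ be the projection of $\G_T$ to $W$. The
lifted lamination is $E\times\La_W$, where $\La_W$ is a $\G$-periodic
lamination of $W$. Every leaf of $\La_W$ has $E(L)=0$. The only nonempty
closed $\G$-invariant union of leaves of $\La_W$ is $\La_W$ itself.

\vskip 2mm

{\it The case $m\ge3$.} We first claim that, for $x$ and $y$ in the same
leaf,
\begin{equation}\tag{$*$}
|x-y|<r/4\quad\Longrightarrow\quad d(x,y)<r .
\end{equation}
By (3.1.2), the pair $(x,y)$ is joined to $(x,x)$ through pairs whose
chords are shorter than $r/2$. By (2.0.1), the leafwise distance of such
a pair is never equal to $r$. This proves $(*)$.

Next we claim that lying in the same leaf is a closed relation. Let
$x_j\to x$ and $z_j\to z$, with $z_j\in L_{x_j}$. By (3.1.1) there are
$x'\in L_x$ and $z'\in L_z$ with $|x'-z'|<r/4$. By (2.0.2) they are
limits of points $x_j',z_j'\in L_{x_j}$. For large $j$, $(*)$ gives
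$d(x_j',z_j')<r$. Then (2.0.3) shows that $L_x=L_z$.

Now fix $\g\in\G$, and put
$$Z_\g=\{x\in\La_W:\ x+\g\in L_x\}.$$
This is the union of the leaves preserved by $\g$. It is closed by the
second claim, and it is $\G$-invariant because $\G$ is commutative. To
see that it is nonempty, apply (3.1.1) to a leaf $L$ and to $L-\g$. We
obtain $x_j,y_j\in L$ with $y_j-x_j\to\g$. After translating each pair by
an element of $\G$ and passing to a subsequence, we may assume that
$x_j\to x$. Then $y_j\to x+\g$, and the second claim gives $x\in Z_\g$.

It follows that $Z_\g=\La_W$ for every $\g$. Thus each leaf is
$\G$-invariant. It is closed by the second claim and embedded by $(*)$.
Hence $\La_W$ is a single embedded leaf, and (1.1.2) holds.

\vskip 2mm

{\it The case $m=2$.} If $\G$ is discrete, it is a lattice in $W$. The
map $T\to W/\G$ then has connected fibers, and (1.1.3) holds.

Suppose that $\G$ is not discrete. Its closure contains a real line
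$\R v$, $v\ne0$. By (2.0.3), the translations in $\R v$ preserve the
lamination. Write a plaque as a graph $w=F(z)$ in linear coordinates in
which $v=(v_1,v_2)$. For small real $s$, the graph of $F(z-sv_1)+sv_2$ is
again a piece of a plaque. So on a smaller disc the function
$$s^{-1}\big(F(z-sv_1)+sv_2-F(z)\big)$$
is identically zero or has no zeros. By Hurwitz's theorem the same holds
for its limit $v_2-v_1F'$. This limit is not identically zero, because
$E(L)=0$. Hence $v$ is nowhere tangent to a leaf.

Choose coordinates with $v=(0,1)$. The slope $dw/dz$ of the leaves is now
a continuous periodic function on $\La_W$, holomorphic along the leaves.
Its modulus attains a maximum, so the slope is constant on some leaf.
That leaf is a line, which contradicts $E(L)=0$.
\end{proof}

For Theorem 1.2 we also need to control the leaves near a minimal set.
This uses the classical description of commuting holonomy germs in real
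codimension one; compare \cite{Pl}. Let $\tilde M\subset V$ be the lift
of $M$.

\begin{lemma}
Let $x\in\tilde M$, and let $E\subset E(L_x)$ be a nonzero complex
subspace in which $E\cap\G_T$ is a lattice. Fix one side of $x$ on a
transverse arc in $\tilde M$. There is a complex hyperplane $E'$ of $E$
such that all leaves meeting this side sufficiently near $x$ are
$E'$-invariant. If $E$-invariant leaves accumulate at $x$ from this side,
then all these nearby leaves are $E$-invariant.
\end{lemma}

\begin{proof}
Choose affine coordinates $(z,z',w)$ centered at $x$, with $z\in E$ and
$T_xL_x=\{w=0\}$. The variable $z'$ is absent if $\dim E=n-1$. Near $x$,
the set $\tilde M$ meets the $w$-axis in a transverse arc. We parametrize
it by $s$, with $x$ at $s=0$ and the chosen side at $s>0$.

Let $\G_0=2(E\cap\G_T)$. Let $B\subset E$ be a ball centered at $0$ which
contains a basis $\g_1,\dots,\g_l$ of $\G_0$ and whose $\G_0$-translates
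cover $E$. Let $\Delta$ be a small ball in the variable $z'$. For small
$s$, the leaf through $s$ contains the graph of a holomorphic function
$f_s$ on $3B\times\Delta$, with $|f_s|<1$. Holonomy along $E$, followed
by translation back to $x$, gives a homomorphism $\g\mapsto h_\g$ from
$\G_0$ to the germs of homeomorphisms of the arc at $0$. These germs are
increasing, because they are squares. For $\g\in\G_0\cap2B$ and small $s$
they satisfy
$$f_s(z+\g,z')=f_{h_\g(s)}(z,z')\qquad\text{on }B\times\Delta .$$
Consequently, as long as the points $h_\g(s)$ stay near $0$, the
functions $f_{h_\g(s)}(z-\g,z')$ patch together to a bounded holomorphic
continuation of $f_s$. Write $h_i=h_{\g_i}$.

Suppose first that each $h_i$ has positive fixed points arbitrarily near
$0$. This is the case if $E$-invariant leaves accumulate from the side
$s>0$. Then there are common positive fixed points arbitrarily near $0$.
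Indeed, if $s$ is fixed by $h_1,\dots,h_{i-1}$ and lies between two small
positive fixed points of $h_i$, then $\lim_jh_i^j(s)$ is fixed by
$h_1,\dots,h_i$. Thus $\G_0$ acts on a small interval $[0,s_1]$. For $s$
in this interval, $f_s$ continues to a bounded holomorphic function on
$E\times\Delta$. By Liouville's theorem it does not depend on $z$. Hence
the leaf through $s$ is $E$-invariant.

Otherwise some $h_i^{\pm1}$ satisfies $h_i^{\pm1}(s)<s$ for all small
$s>0$. Choose a parameter $\sigma$, tending to $+\infty$ as $s\to0$, in
which this map is $\sigma\mapsto\sigma+1$. The germs $h_\g$ commute with
this translation. They therefore extend by periodicity to commuting
homeomorphisms of $\R$. Their Poincar\'e translation numbers define a
nonzero homomorphism $\tau:\G_0\to\R$ such that
$$|h_\g(\sigma)-\sigma-\tau(\g)|<1\qquad\text{for all }\g,\ \sigma .$$
Extend $\tau$ to a real linear form on $E$. For any constant $C$, the
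inequality shows that the points $h_\g(s)$ with $\tau(\g)>-C$ are all
near $0$, provided that $s$ is small enough. So $f_s$ continues to a
bounded holomorphic function on $\{\tau>-1\}\times\Delta$. By Liouville's
theorem it is constant in the directions of the complex hyperplane
$E'=\ker\tau\cap i\ker\tau$. Hence the leaf through $s$ is
$E'$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
We first show that a compact leaf $D$ of $M$ is a translate of a
subtorus. Identify a smooth tubular neighborhood of $D$ with its normal
bundle $N$. Near the zero section, $M$ meets each fiber in an arc, and
the flow boxes trivialize this family of arcs. After passing to a cover
of $D$ of degree at most two, we can orient the arcs consistently. Take a
partition of unity $\{\chi_i\}$ subordinate to the trivializations. In
the $i$-th trivialization take the section $\e\chi_i$, with $\e$ small,
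and extend it by zero. The pointwise maximum of these sections is
continuous and nowhere zero. Hence $c_1(N)=0$ in real cohomology.

On the other hand, $N$ is the pullback of $\mathcal O(1)$ by the Gauss
map $G:D\to\mathbb P(V^*)$. If $\omega$ is a K\"ahler form on $T$, it
follows that $\int_DG^*\omega_{FS}\wedge\omega^{n-2}=0$. So $G$ is
constant, as claimed.

The closure of every leaf contains a minimal lamination. We distinguish
three cases.

\vskip 2mm

{\it Case 1: some minimal lamination in $M$ is linear, with noncompact
leaves.} It is a translate of a real subtorus of real codimension at most
one. By invariance of domain and the connectedness of $M$, it equals $M$.
Thus (1.2.1) holds, and the leaves are parallel hyperplanes.

\vskip 2mm

{\it Case 2: some minimal lamination $\La\subset M$ is not linear.} By
the first step and Theorem 1.1, it has no compact leaf, and
$\La=\pi^{-1}(\La_1)$ for a quotient $\pi:T\to T'$ of dimension two. Let
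$E=\ker d\pi$. The leaves of $\La_1$ satisfy $E(L)=0$, since $\La_1$ is
minimal and not linear.

Because $\La$ is minimal and is not a compact leaf, it meets a transverse
arc in a set without isolated points. This set is closed, so it is
uncountable, and some point $x$ of it is a limit from both sides. By
Lemma 3.2, all leaves near $x$ are $E$-invariant.

Let $\Omega$ be the interior in $M$ of the union of the $E$-invariant
leaves. It is a union of leaves and contains $x$. By minimality it
contains $\La$. If $\Omega\ne M$, its boundary is a nonempty compact
union of $E$-invariant leaves disjoint from $\La$. Then $\pi(\p\Omega)$
is a lamination of $T'$ at positive distance from $\La_1$. After lifting
to $\C^2$, this contradicts (3.1.1). So all leaves of $M$ are
$E$-invariant, and (1.2.2) holds.

\vskip 2mm

{\it Case 3: every minimal lamination in $M$ is a compact leaf.} These
leaves are disjoint translates of subtori of codimension one, so they are
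parallel to one hyperplane $H\subset V$. They are the fibers of a
quotient map $p:T\to C$ onto an elliptic curve, over a compact set
$K\subset C$. This gives (1.2.3). It remains to find a common invariant
subspace of dimension $n-2$.

Every leaf which is not a fiber accumulates on a compact leaf. By Lemma
3.2, it is invariant under some hyperplane $E'$ of $H$. For each such
hyperplane, let $U_{E'}\subset C-K$ be the image under $p$ of the union
of the $E'$-invariant leaves which are not fibers. This set is open,
because $p$ is holomorphic and nonconstant on these leaves. It is closed
in $C-K$, because the $E'$-invariant leaves form a compact set.

If $E'\ne E''$, then $U_{E'}$ and $U_{E''}$ are disjoint. Indeed, two
affine hyperplanes parallel to $E'$ and $E''$ in a translate of $H$ must
meet. The two leaves containing them would coincide. This leaf would be
invariant under $E'+E''=H$, so it would be a fiber. Therefore, if $C-K$
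is connected, at most one $U_{E'}$ is nonempty, and all leaves are
invariant under one hyperplane of $H$.

Suppose finally that $C-K$ is disconnected. By duality,
$\check H^1(K;\Z/2)\ne0$. The set $K$ is locally homeomorphic to a closed
subset of a transverse arc, so its components are points, arcs or
circles. The \v Cech cohomology of a compact space vanishes in positive
degrees if it does so for each component. Hence $K$ contains a circle
$J$. By invariance of domain, $M=p^{-1}(J)$. All leaves are then
$H$-invariant, and the proof is complete.
\end{proof}

\end{document}
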